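\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\title{Optimal Threshold for Robust Universality\\ at the Bollob\'as--Eldridge--Catlin Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}

\begin{document}
\maketitle

\begin{abstract}
A graph on $n$ vertices is $\Delta$-universal if it contains every $n$-vertex graph of maximum degree at most $\Delta$. Let $G_p$ be obtained from a graph $G$ by keeping each edge independently with probability $p$. We prove that for every $\Delta\ge2$ there is a constant $C$ such that, if $G$ has $n$ vertices and minimum degree at least $\frac{\Delta n-1}{\Delta+1}$, and
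$p\ge C(n^{-1}\log^{1/\Delta}n)^{2/(\Delta+1)}$,
then $G_p$ is $\Delta$-universal with high probability. The degree condition is best possible, and the bound on $p$ is best possible up to the value of $C$. This proves a conjecture of Allen, B\"ottcher, Corsten, Davies, Jenssen, Morris, Roberts and Skokan.
\end{abstract}

\section{Introduction}

Two classical kinds of theorem guarantee that a graph has a given spanning subgraph. In the first the host is the binomial random graph $G(n,p)$, and one asks how large $p$ must be for the subgraph to appear \emph{with high probability} (whp). In the second the host is arbitrary, and one asks how large its minimum degree must be. The basic example for both is a \emph{$K_{\Delta+1}$-factor}, a partition of the vertex set into cliques of order $\Delta+1$. Suppose that $\Delta+1$ divides $n$. Johansson, Kahn and Vu \cite{JKV} proved that the threshold for such a factor in $G(n,p)$ is
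$$
p^*(n,\Delta):=\left(n^{-1}\log^{1/\Delta}n\right)^{\frac2{\Delta+1}},
$$
and Hajnal and Szemer\'edi \cite{HS} proved that minimum degree $\Delta n/(\Delta+1)$ forces one.

Let $\cH(n,\Delta)$ be the family of $n$-vertex graphs of maximum degree at most $\Delta$, and call an $n$-vertex graph \emph{$\Delta$-universal} if it contains all of them. In both settings the clique factor has long been expected to be the main obstacle to universality.

For random graphs, Alon, Capalbo, Kohayakawa, R\"odl, Ruci\'nski and Szemer\'edi \cite{ACK} proved an almost-spanning universality theorem for $p\ge C(\log n/n)^{1/\Delta}$. Dellamonica, Kohayakawa, R\"odl and Ruci\'nski \cite{DKRR} made it spanning for $\Delta\ge3$, and Ferber and Nenadov \cite{FN} improved the exponent. Ferber, Kronenberg and Luh \cite{FKL} proved that $p^*(n,2)$ is the threshold for $2$-universality, and conjectured the corresponding statement for all $\Delta$. Recently Campos, Morris, Morris and Riordan \cite{CMMR} reached $n^{-2/(\Delta+2)+o(1)}$, using a container theorem of Campos and Cheng \cite{CC}. Ortega \cite{Ort} proved the estimate that their method needed to reach $n^{-2/(\Delta+1)+o(1)}$. Han and Zhan (see the account in \cite{Ort}) replaced the factor $n^{o(1)}$ by $O(\log n)$.

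For dense hosts, Bollob\'as and Eldridge \cite{BE} and Catlin \cite{Cat} conjectured that minimum degree $(\Delta n-1)/(\Delta+1)$ forces $\Delta$-universality. Aigner and Brandt \cite{AB} proved this for $\Delta=2$. For every fixed $\Delta$ and large $n$ it was recently proved by Lin and Yang \cite{LY} and, independently, by Kim and Liu (see the account in \cite{Ore}).

The two settings meet in the notion of \emph{robustness}, introduced by Krivelevich, Lee and Sudakov \cite{KLS}. Here one starts from a graph $G$ of large minimum degree and studies the subgraph $G_p$ in which each edge is kept independently with probability $p$. Allen, B\"ottcher, Corsten, Davies, Jenssen, Morris, Roberts and Skokan \cite{ABC} for $\Delta=2$, and Pham, Sah, Sawhney and Simkin \cite{PSSS} in general, proved that the Hajnal--Szemer\'edi theorem survives in $G_p$ for $p\ge Cp^*(n,\Delta)$. Allen, B\"ottcher, Kohayakawa and Neve \cite{ABKN} embedded any \emph{one} given $H\in\cH(n,\Delta)$ in $G_p$, under the stronger assumption $\delta(G)\ge(1-\frac1{2\Delta}+\gamma)n$, for $p\ge Cn^{-1/m_1(H)}\log n$. Here $m_1(H)$ is the maximum of $e(F)/(v(F)-1)$ over the subgraphs $F$ of $H$ with at least two vertices. The following conjecture asks for the optimal degree, the optimal probability and universality all at once.

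\begin{conjecture}[{\cite[Conjecture 10.3]{ABC}}]\label{conj}
For every $\Delta\ge2$ there is $C$ such that, if $G$ has $n$ vertices, $\delta(G)\ge\Delta n/(\Delta+1)$ and $p\ge Cp^*(n,\Delta)$, then whp $G_p$ is $\Delta$-universal.
\end{conjecture}

To our knowledge this was open for every $\Delta\ge2$. We prove it, under the exact degree condition of Bollob\'as, Eldridge and Catlin.

\begin{theorem}\label{thm:main}
For every integer $\Delta\ge2$ there is a constant $C$ such that the following holds. If $G$ is a graph on $n$ vertices with $\delta(G)\ge\frac{\Delta n-1}{\Delta+1}$, and $p\ge Cp^*(n,\Delta)$, then whp $G_p$ is $\Delta$-universal.
\end{theorem}

\begin{remark}
Both conditions are needed already for a clique factor. If $\Delta+1$ divides $n$, there are graphs of minimum degree $\frac{\Delta n}{\Delta+1}-1$ with an independent set of size $\frac n{\Delta+1}+1$. If $p\le cp^*(n,\Delta)$ for a small constant $c$, then whp some vertex of $G(n,p)$ lies in no $K_{\Delta+1}$. The case $G=K_n$ of Theorem \ref{thm:main} is the conjecture from \cite{FKL}.
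\end{remark}

For graphs with no copy of $K_{\Delta+1}$, both conditions can be relaxed.

\begin{theorem}\label{thm:free}
For every $\Delta\ge2$ there is $\gamma>0$ such that the following holds for all fixed $\lambda\ge1$ and $0<\alpha<1/\lambda$, and all large $n$. Let $G$ have $n$ vertices and $\delta(G)\ge(\frac\Delta{\Delta+1}-\gamma)n$, and let $p\ge n^{-\alpha}$. With probability at least $1-n^{-3}$, the graph $G_p$ contains every $K_{\Delta+1}$-free $H\in\cH(n,\Delta)$ with $m_1(H)\le\lambda$.
\end{theorem}

To prove Theorem \ref{thm:free} we follow the approach to universality of \cite{CMMR,Ort}, showing that the copies of $H$ have no cover of small weight. For this we must embed $H$ in $G$ while avoiding a given sparse family of subgraphs. We start from a homomorphism lemma of Lin and Yang \cite{LY} and remove the forbidden subgraphs in boundedly many rounds of random swaps.

A general $H\in\cH(n,\Delta)$ consists of disjoint copies of $K_{\Delta+1}$ and a $K_{\Delta+1}$-free part $H'$. When $H'$ is large, it suffices to prepare one vertex set for each possible order of $H'$. A reduction to polynomially many sets was used for $\Delta=2$ in \cite{FKL}, and we choose the sets by sampling whole cliques from a tiling, as in \cite{LY}. When $H'$ is small, its vertex set has to depend on $H'$, and the rest of the graph must still have a clique factor. Such a factor is missing with polynomially small probability, which is too large for a union bound. We instead build a reservoir from which \emph{every} balanced set can be deleted. The construction combines Montgomery's template \cite{Mon} with a shattering argument, which turns a statement about almost all choices into a statement about all choices on a random set of coordinates.

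It would be interesting to know whether Theorem \ref{thm:free} holds for $p\ge Cn^{-1/\lambda}\log n$.

\subsection{Notation}
Throughout, $\Delta\ge2$ is fixed and
$$r:=\Delta+1.$$
All constants may depend on $\Delta$, the integer $n$ is large, and all estimates are uniform in the graphs involved. We write $a\ll b$ if $a$ is small enough in terms of $b$. The closed neighborhood of a vertex or set $X$ in the graph $H$ being embedded is $N[X]$. For a set of edges $J$, the set of their endpoints is $V(J)$.

An \emph{embedding} is an injective homomorphism. We identify a map with its set of pairs $(x,\varphi(x))$, so $\sigma\subseteq\varphi$ means that $\varphi$ extends $\sigma$. A map \emph{involves} the elements of its domain and of its image. A \emph{tiling} of $G$ is a family of disjoint $r$-sets that span cliques of $G$. For a finite set $Z$, we let $Z_p$ be its $p$-random subset. When $G$ has $n$ vertices, $\cQ(C)$ is the random family that contains each $r$-subset of $V(G)$ independently with probability $Cn^{-\Delta}\log n$.

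\subsection{Organization of the Paper}
Section \ref{sec:tools} collects the results that we quote and states three key lemmas. In Section \ref{sec:main} we deduce Theorem \ref{thm:main} from these lemmas and Theorem \ref{thm:free}. Appendix \ref{app:prep} contains preparatory material. Theorem \ref{thm:free} and the first key lemma are proved in Appendix \ref{app:embed}, and the other two key lemmas in Appendix \ref{app:tile}.

\section{Tools and auxiliary results}\label{sec:tools}

\subsection{Probabilistic Tools}
A random set $S$ is \emph{$\theta$-spread} if $\Pr[T\subseteq S]\le\theta^{|T|}$ for every fixed set $T$. This applies in particular to random maps. Conditioning on an event of probability at least $1/2$ leaves a $\theta$-spread set $2\theta$-spread. A uniformly random bijection between two $N$-sets is $(e/N)$-spread.

\begin{theorem}[Frankston, Kahn, Narayanan and Park \cite{FKNP}; see {\cite[Theorem 1.2]{PSSS}}]\label{thm:FKNP}
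There is an absolute constant $K$ such that, if a family $\cF\subseteq2^Z$ supports a $\theta$-spread distribution and $p\ge K\theta\log|Z|$, then $Z_p$ contains a member of $\cF$ with probability $1-o(1)$ as $|Z|\to\infty$.
\end{theorem}

For a family $\cC$ of nonempty sets, let $w_q(\cC):=\sum_{F\in\cC}q^{|F|}$. A set \emph{avoids} $\cC$ if it contains no member of $\cC$, and $\cC$ \emph{covers} $\cF$ if no member of $\cF$ avoids $\cC$.

\begin{theorem}[Ortega {\cite[Theorem 1.1]{Ort}}]\label{thm:Ort}
Let $k\ge2$ and $|Z|\ge3$, and let $\cF$ be a family of nonempty subsets of $Z$ of size at most $k$. Let $\kappa=2^{10}\log k\log|Z|$ and $0<q<1/\kappa$. Then
$$\Pr[Z_{\kappa q}\text{ avoids }\cF]\le\exp\Big(-\frac\kappa4\min\{w_q(\cC):\cC\text{ covers }\cF\}\Big).$$
\end{theorem}

\begin{corollary}\label{cor:cover}
Let $|Z|\le n^3$, $\cF\subseteq2^Z$ and $t>0$. Suppose that every family $\cC$ of nonempty subsets of $Z$ with $w_q(\cC)\le t$ is avoided by some member of $\cF$. If $q\log^3n\le p\le1$, then $Z_p$ contains a member of $\cF$ with probability at least $1-e^{-t}$.
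\end{corollary}

\begin{proof}
We may assume that $\emptyset\notin\cF$. Enlarge $Z$ to size $n^3$ and apply Theorem \ref{thm:Ort} with $k=n^3$, noting that $4\le\kappa<\log^3n$.
\end{proof}

\begin{theorem}[Riordan \cite{Rio} for $r\ge4$, Heckel \cite{Hec} for $r=3$]\label{thm:couple}
There is $\eps>0$ such that for $p\le n^{-2/r+\eps}$ one can couple $G(n,p)$ with the binomial random $r$-uniform hypergraph of density $\frac12p^{\binom r2}$ so that whp every hyperedge spans a clique of $G(n,p)$.
\end{theorem}

\subsection{Pseudo-random properties}
A pair $(A,B)$ of disjoint vertex sets is \emph{$\eps$-regular} if its density $d(A,B)$ differs by at most $\eps$ from $d(A',B')$ whenever $A'\subseteq A$, $B'\subseteq B$, $|A'|\ge\eps|A|$ and $|B'|\ge\eps|B|$. We use Szemer\'edi's regularity lemma, including its degree form, and the following standard facts (see \cite{KS,ADLRY}).
\begin{enumerate}[(R1)]
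\item If $(A,B)$ is $\eps$-regular of density at least $d$, and $B'\subseteq B$ has size at least $\eps|B|$, then at most $\eps|A|$ vertices of $A$ have fewer than $(d-\eps)|B'|$ neighbors in $B'$.
\item Let $\eps\ll\beta,1/b$, and let $(A,B)$ be $\eps$-regular of density $d$. Sample $b$ vertices from each side, uniformly and independently. The $b\times b$ adjacency matrix of the sample is within total variation distance $\beta$ of a matrix of independent Bernoulli$(d)$ entries.
\item Let $\eps\ll\eps'$, and let $(A,B)$ be $\eps$-regular of density $d$. Uniformly random subsets of $A$ and $B$, of given sizes tending to infinity, whp form an $\eps'$-regular pair of density at least $d-\eps'$.
\end{enumerate}

\begin{definition}
Disjoint sets $U_1,\dots,U_r$ form an \emph{$(\eps,d)$-system} if, for all $i\ne j$, the pair $(U_i,U_j)$ is $\eps$-regular of density at least $d$, and every vertex of $U_i$ has at least $(d(U_i,U_j)-\eps)|U_j|$ neighbors in $U_j$. We write $U=U_1\cup\dots\cup U_r$.
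\end{definition}

If $\eps\ll d$, then deleting a $o(1)$ fraction of each part leaves a $(3\eps,d/2)$-system.

\subsection{Clique factors and colorings}

\begin{theorem}[Pham, Sah, Sawhney and Simkin {\cite[Theorems 1.8 and 1.10]{PSSS}}]\label{thm:PSSS}
\leavevmode
\begin{enumerate}[(a)]
\item If $r$ divides $n$ and an $n$-vertex graph has minimum degree at least $\Delta n/r$, then its $K_r$-factors, viewed as sets of $r$-sets, support an $O(n^{-\Delta})$-spread distribution.
\item If $1/u\ll\eps\ll d$ and all parts of an $(\eps,d)$-system have size $u$, then its partitions into cliques with one vertex in each part support an $O_{d,\eps}(u^{-\Delta})$-spread distribution.
\end{enumerate}
\end{theorem}

\begin{theorem}[Hajnal and Szemer\'edi \cite{HS}]\label{thm:HS}
Every graph of maximum degree at most $\Delta$ has a proper $r$-coloring whose class sizes differ by at most one.
\end{theorem}

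\begin{lemma}[Lin and Yang {\cite[Lemma 3.1]{LY}}]\label{lem:LY}
There is $\kappa>0$ such that the following holds for every $k$ and all large $u$. Let $R$ be a graph on $[k]$ with $\delta(R)\ge(1-1/r-\kappa)k$, and let $H\in\cH(ku,\Delta)$ be $K_r$-free. Then every homomorphism from an induced subgraph of $H$ to $R$ with fibers of size at most $\kappa u$ extends to a homomorphism $H\to R$ with all fibers of size $u$.
\end{lemma}

The statement in \cite{LY} assumes, in place of $K_r$-freeness, that a fixed positive fraction of the vertices are \emph{flexible}. This means that they have degree less than $\Delta$, or are the center of one induced three-vertex path and an end of another. In a $K_r$-free graph, a vertex that is not flexible lies in a non-complete component of order $r$, and such a component has a vertex of degree less than $\Delta$. So at least a $1/r$ fraction of the vertices are flexible.

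\begin{lemma}\label{lem:density}
Every $K_r$-free graph $H$ of maximum degree at most $\Delta$ has $m_1(H)\le\frac{r^2-1}{2r}$.
\end{lemma}

\begin{proof}
Consider a subgraph with $v\ge2$ vertices and $e$ edges. The ratio $e/(v-1)$ is at most $\frac{r-1}2$ if $v<r$, at most $\frac r2-\frac1{r-1}$ if $v=r$, and at most $\frac{\Delta v}{2(v-1)}\le\frac{r^2-1}{2r}$ if $v>r$.
\end{proof}

\subsection{Three key lemmas}
The first lemma embeds all small sparse graphs in a reservoir, respecting a given coloring.

\begin{lemma}[Reservoir Lemma]\label{lem:res}
For all $\lambda\ge1$, $0<\alpha<1/\lambda$ and $d>0$ there is $\eps>0$ with the following property. Let $R_1,\dots,R_r\subseteq V(G)$ be disjoint sets of size $N-1$ or $N$, any two of which form an $\eps$-regular pair of density at least $d$, and let $p\ge N^{-\alpha}$. Then whp, as $N\to\infty$, every properly $r$-colored graph $H$ with $v(H)\le N/\log N$, maximum degree at most $\Delta$ and $m_1(H)\le\lambda$ has an embedding in $G_p$ that maps color class $i$ into $R_i$ for each $i$.
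\end{lemma}

The second lemma tiles all of $G$ outside one system. It is the only place where we use the exact minimum degree.

\begin{lemma}[Tiling Lemma]\label{lem:tile}
There is $d>0$ such that for every $\eps>0$ there are $c,C>0$ with the following property. Let $G$ have $n$ vertices and $\delta(G)\ge(\Delta n-1)/r$. Then whp there are a tiling $\cT\subseteq\cQ(C)$ of $G$ with $\lfloor n/r\rfloor$ members, and an $(\eps,d)$-system $U_1,\dots,U_r$ in $G$, such that the sizes $|U_i|$ are at least $cn$ and differ by at most one, and $V(G)\setminus U$ is a union of members of $\cT$.
\end{lemma}

The third lemma tiles the system after the removal of any balanced subset of a reservoir.

\begin{lemma}[Absorbing Lemma]\label{lem:abs}
For every $d>0$ there is $\eps>0$ such that for every $c>0$ there is $C$ with the following property. Let $U_1,\dots,U_r$ be an $(\eps,d)$-system in an $n$-vertex graph $G$, with $|U_i|=u+e_i$, where $u\ge cn$ and $e_i\in\{0,1\}$. Let $\sqrt n\le N\le n/\log^2n$, and let $R_i\subseteq U_i$ have size $N-1+e_i$. Then whp the following holds. For every $j\ge0$ and every $L\subseteq\bigcup_iR_i$ with $|L\cap R_i|=j+e_i$ for all $i$, the family $\cQ(C)$ contains a $K_r$-factor of $G[U\setminus L]$.
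\end{lemma}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proof}
Let $s\in\{0,\dots,\Delta\}$ be the residue of $n$ modulo $r$. Every copy of $K_r$ in a graph $H\in\cH(n,\Delta)$ is a component. Let $H'$ be the union of the other components, so that $H'$ is $K_r$-free and $v(H')\equiv s\pmod r$. Put $\lambda=\frac{r^2-1}{2r}$. Then $1\le\lambda<r/2$, and $m_1(H')\le\lambda$ by Lemma \ref{lem:density}. Fix $\alpha$ and $\nu$ with
$$2/r<\alpha<1/\lambda,\qquad 1/2<\nu<1,\qquad\alpha\nu>2/r,$$
and let $N=\lceil n^\nu\log n\rceil$. We split $\cH(n,\Delta)$ into
$$\cH_1:=\{H:v(H')\ge n^\nu\}\qquad\text{and}\qquad\cH_2:=\{H:v(H')<n^\nu\}.$$

Take $d$ from Lemma \ref{lem:tile}. Take $\eps'\le d/2$ from Lemma \ref{lem:res}, applied with $\lambda,\alpha$ and $d/2$. Let $\eps\ll\eps'$ be small enough for (R3) and Lemma \ref{lem:abs}. Take $c$ from Lemma \ref{lem:tile}, and let $C'$ be large enough for Lemmas \ref{lem:tile} and \ref{lem:abs}.

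By monotonicity we may assume that $p=Cp^*(n,\Delta)$, where $C$ is large in terms of $C'$. We can couple so that $G_p$ contains three independent copies $G_1,G_2,G_3$ of $G_{p/3}$. Since $p^*(n,\Delta)^{\binom r2}=n^{-\Delta}\log n$, Theorem \ref{thm:couple} lets us couple $G_1$ with two independent copies $\cQ_1,\cQ_2$ of $\cQ(C')$ so that whp every clique of $G$ in $\cQ_1\cup\cQ_2$ is a clique of $G_1$. The graphs $G_2$ and $G_3$ are independent of this coupling. Note that $p/3\ge m^{-\alpha}$ for every $m\ge n^\nu$.

\medskip
{\bf Phase 1.} Preparing the cliques.

Expose $\cQ_1$, and take $\cT$ and $U_1,\dots,U_r$ from Lemma \ref{lem:tile}. Write $|U_i|=u+e_i$, where $u=\min_i|U_i|$. As $|U|\equiv n\pmod r$, we have $\sum_ie_i=s$. By (R3) we can fix sets $R_i\subseteq U_i$ of size $N-1+e_i$, any two of which form an $\eps'$-regular pair of density at least $d/2$. Now expose $\cQ_2$. Whp it satisfies the conclusion of Lemma \ref{lem:abs} for these sets.

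\medskip
{\bf Phase 2.} Embedding $\cH_1$.

Let $n^\nu\le m\le n$ with $m\equiv s\pmod r$. Let $W_m$ consist of the $s$ vertices missed by $\cT$ and the vertices of $(m-s)/r$ members of $\cT$ sampled without replacement. The expected number of non-neighbors of a given vertex in $W_m$ is at most $m/r+O(1)$. By Hoeffding's inequality and a union bound over the $n$ vertices, we can fix $W_m$ so that $\delta(G[W_m])\ge(1-1/r-\gamma)m$, where $\gamma$ is as in Theorem \ref{thm:free}.

Expose $G_2$. By Theorem \ref{thm:free}, with probability at least $1-\sum_{m\ge n^\nu}m^{-3}=1-o(1)$, every $G_2[W_m]$ contains all $K_r$-free members of $\cH(m,\Delta)$. Given $H\in\cH_1$, embed $H'$ in $G_2[W_m]$ with $m=v(H')$, and use the members of $\cT$ outside $W_m$ for the other components.

\medskip
{\bf Phase 3.} Embedding $\cH_2$.

Expose $G_3$. Whp it satisfies the conclusion of Lemma \ref{lem:res} for $R_1,\dots,R_r$. Let $H\in\cH_2$ and write $v(H')=jr+s$, noting that $v(H')\le N/\log N$. By Theorem \ref{thm:HS}, the graph $H'$ has a proper coloring with classes of sizes $j+e_1,\dots,j+e_r$. Hence $G_3$ contains a copy of $H'$ on a set $L\subseteq\bigcup_iR_i$ with $|L\cap R_i|=j+e_i$ for all $i$. By Phase 1, the family $\cQ_2$ contains a $K_r$-factor of $G[U\setminus L]$, and $\cT$ contains a $K_r$-factor of $G-U$. Together they complete a copy of $H$ in $G_p$.
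\end{proof}

\appendix

\section{Preparatory Lemmas}\label{app:prep}

\subsection{Shattering a Random Set}
A family $\cA\subseteq[D]^\Omega$ \emph{shatters} $J\subseteq\Omega$ if every map $J\to[D]$ is the restriction of a member of $\cA$. The next lemma is a form of the Sauer--Shelah lemma. For $D=2$ it is due to Pajor \cite{Paj}, and larger alphabets were studied by Karpovsky and Milman \cite{KM}.

\begin{lemma}\label{lem:shatter}
Every $\cA\subseteq[D]^\Omega$ shatters the random set $\Omega_{1/D}$ with probability at least $|\cA|/D^{|\Omega|}$.
\end{lemma}

\begin{proof}
We use induction on $|\Omega|$, the case $\Omega=\emptyset$ being trivial. Fix $i\in\Omega$, and split $\cA$ into slices $\cA_1,\dots,\cA_D\subseteq[D]^{\Omega\setminus\{i\}}$ according to the value at $i$. Condition on $J'=\Omega_{1/D}\setminus\{i\}$, and let $t$ be the number of slices that shatter $J'$. If $t\ge1$ then $\cA$ shatters $J'$, and if $t=D$ then it also shatters $J'\cup\{i\}$. So the conditional probability of shattering is at least $t/D$. Now average over $J'$ and apply the induction hypothesis to each slice.
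\end{proof}

\subsection{Flexible Bipartite Graph}

\begin{lemma}[Montgomery {\cite[Lemma 2.8]{Mon}}]\label{lem:template}
For every large $N$ there is a bipartite graph of maximum degree at most $40$, with classes $X$ and $Y\cup Z$, where $|X|=3N$ and $|Y|=|Z|=2N$, such that for every $N$-set $Z'\subseteq Z$ there is a perfect matching between $X$ and $Y\cup Z'$.
\end{lemma}

\subsection{Spread Almost-embeddings}
Fix constants $0<\eta\ll\gamma\ll1/\Delta$; this $\gamma$ is the one in Theorem \ref{thm:free}. Call $(G,H)$ an \emph{admissible pair} if $G$ has $n$ vertices, $\delta(G)\ge(1-1/r-\gamma)n$, and $H\in\cH(n,\Delta)$ is $K_r$-free. The following lemma combines Lemma \ref{lem:LY} with a simple version of the random greedy algorithm of \cite{KSS}.

\begin{lemma}\label{lem:almost}
Let $0<\zeta\le\eta$ be fixed, let $(G,H)$ be admissible, and let $\varphi$ embed $H[P]$ in $G$, where $|P|\le\eta n$. There are a random bijection $\varphi':V(H)\to V(G)$ extending $\varphi$, and a random set $D\subseteq V(H)\setminus P$ with $|D|\le\zeta n$, such that $\varphi'$ embeds $H-D$ and $\varphi'\setminus\varphi$ is $O_\zeta(1/n)$-spread.
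\end{lemma}

\begin{proof}
Put $c=(\gamma/2)^\Delta\zeta/4$ and let $\eps\ll c$. Apply the degree form of the regularity lemma to $G-\varphi(P)$. We obtain clusters $V_1,\dots,V_k$ of a common size $u$, which cover all but $\eps n$ of its vertices, with $k=O_\eps(1)$. The graph $R$ on $[k]$ formed by the $\eps$-regular pairs of density at least $\gamma$ has $\delta(R)\ge(1-1/r-3\gamma)k$. Let $H_0$ be an induced subgraph of $H-P$ on $ku$ vertices.

Call $x\in V(H_0)$ \emph{restricted} if it has a neighbor in $P$. For such $x$, let $I_x$ be the common neighborhood in $G$ of the images of its neighbors in $P$. We assign the restricted vertices to clusters one at a time. We require of the cluster $V_i$ chosen for $x$ that $|I_x\cap V_i|\ge\gamma u$, and that $i$ is adjacent in $R$ to the clusters of the previously assigned neighbors of $x$. If $x$ has $j$ neighbors in $P$, the first requirement excludes at most
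$$\frac{j(1/r+\gamma)n}{(1-\gamma)u}\le j(1/r+3\gamma)k$$
clusters. The second excludes at most $(\Delta-j)(1/r+3\gamma)k$. At least $k/(2r)$ clusters remain, and we choose one that has been used least. There are at most $\Delta\eta n$ restricted vertices, so no cluster is used more than $4r\Delta\eta u$ times. By Lemma \ref{lem:LY} the assignment extends to a homomorphism $\psi:H_0\to R$ with all fibers of size $u$.

Now process the vertices of $H_0$ in a fixed order, with the restricted ones first. The \emph{candidates} for $x$ are the unused vertices of $V_{\psi(x)}$ adjacent to the images of all embedded neighbors of $x$, including those in $P$. If there are at least $cu$ candidates, map $x$ to a uniformly random one. Otherwise skip $x$.

We claim that whp fewer than $\zeta u/4$ vertices are skipped in each fiber. If not, there are $i$ and sets $X\subseteq\psi^{-1}(i)$ and $Y\subseteq V_i$ of size $\lceil\zeta u/4\rceil$ such that all of $X$ is skipped and $Y$ is never used. Fix $i,X,Y$ in advance. For $x\in X$, start with $Y_x=I_x\cap V_i$ if $x$ is restricted, and with $Y_x=Y$ otherwise. Whenever a neighbor of $x$ in $H_0$ is embedded, intersect $Y_x$ with the neighborhood of its image. Call a step \emph{unlucky} if it reduces some $Y_x$ of size at least $\eps u$ to less than a $\gamma/2$ fraction of that size. By (R1), each step is unlucky with conditional probability at most $\Delta\eps/c$.

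Suppose that $Y$ is never used and that no step at a neighbor of $x\in X$ is unlucky. If $x$ is unrestricted, it has at least $(\gamma/2)^\Delta|Y|\ge cu$ candidates. If it is restricted, it has at least $(\gamma/2)^\Delta\gamma u-4r\Delta\eta u\ge cu$ candidates. In both cases $x$ is not skipped. So our event requires at least $|X|/\Delta$ unlucky steps among the at most $\Delta u$ neighbors of $X$. Its probability is at most
$$2^{\Delta u}(\Delta\eps/c)^{\zeta u/(4\Delta)}\le8^{-u}.$$
There are at most $k4^u$ choices of $i,X,Y$, and the claim follows.

Condition on the event in the claim. Choose $D\subseteq V(H)\setminus P$ of size $\lfloor\zeta n\rfloor$ containing all vertices that are not yet embedded. Erase the images of the vertices of $D$, and map $D$ onto the unused vertices by a uniformly random bijection. The greedy map is $(2/(cu))$-spread and, conditionally on it, the bijection is $(e/|D|)$-spread. Summing over the ways to divide a set of pairs between the two maps shows that $\varphi'\setminus\varphi$ is $(2/(cu)+e/|D|)$-spread.
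\end{proof}

\section{Proofs of the Embedding Results}\label{app:embed}

Fix $\lambda\ge1$ and $0<\alpha<1/\lambda$. Choose an integer $h\ge2$ such that $\xi:=1/h$ satisfies $7\xi\le1/\lambda-\alpha$, and set
$$q:=n^{-1/\lambda+6\xi},\qquad\theta:=\frac{\log n}n.$$
Thus $n^{-\alpha}\ge qn^\xi$.

\subsection{From Covers to Forbidden Maps}
Let $G$ be any graph, and let $\cC$ be a family of nonempty subsets of $E(G)$. Call a vertex $v$ \emph{heavy} if
$$\sum_{F\in\cC:\ v\in V(F)}(q/2)^{|F|}>n^{2\xi},$$
and \emph{light} otherwise. Since $|V(F)|\le2|F|\le2^{|F|}$,
\begin{equation}\label{eq:heavy}
\text{the number of heavy vertices is at most }w_q(\cC)n^{-2\xi}.
\end{equation}

For $A\subseteq V(H)$, let $E_A$ be the set of edges of $H$ that are not contained in $A$. Call $A$ \emph{safe} if
$$(1/\lambda-2\xi)|J|\le|V(J)\setminus A|\qquad\text{for every }J\subseteq E_A.$$
Let $\varphi_0$ embed $H[A]$ in $G$. A partial injection $\sigma$ from $V(H)\setminus A$ to $V(G)\setminus\varphi_0(A)$ is \emph{forbidden} if there is $J\subseteq E_A$ with $\dom\sigma=V(J)\setminus A$ and $(\varphi_0\cup\sigma)(J)\in\cC$. If an embedding $\varphi\supseteq\varphi_0$ contains no forbidden map, then $\varphi(E_A)$ avoids $\cC$.

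\begin{lemma}\label{lem:local}
Let $H$ have at most $n$ vertices, maximum degree at most $\Delta$ and $m_1(H)\le\lambda$. Suppose that $w_q(\cC)\le n\log^2n$, that $A$ is safe, and that $\varphi_0(a)$ is light for every $a\in A$ with a neighbor outside $A$. If $z$ is a vertex of $H-A$ or a light vertex of $G$, then
$$\sum_{\sigma\text{ forbidden, involving }z}\theta^{|\sigma|}\le n^{-\xi}.$$
\end{lemma}

\begin{proof}
Fix $F\in\cC$ with $\ell$ edges, and suppose that $f$ of its components are disjoint from $\varphi_0(A)$. A forbidden map $\sigma$ arising from $F$ is determined by the preimages of the vertices of $F$. Exploring a spanning tree of each component, from a vertex of $\varphi_0(A)$ when there is one, shows that there are at most $n^f\Delta^\ell$ such maps. Apply $m_1(H)\le\lambda$ to the $f$ components, and safety to the others. This gives
$$f+(1/\lambda-2\xi)\ell\le|\sigma|\le2\ell.$$
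So the sum of $\theta^{|\sigma|}$ over the maps arising from $F$ is at most
\begin{equation}\label{eq:oneF}
\big(\Delta n^{-1/\lambda+2\xi}\log^2n\big)^\ell\le(q/2)^\ell n^{-3.5\xi\ell}.
\end{equation}
If $z$ is a light vertex of $G$, summing over the $F$ with $z\in V(F)$ gives at most $n^{-1.5\xi}$.

Now let $z\in V(H)\setminus A$. First consider the maps for which the component of $z$ in $J$ is disjoint from $A$. That component can be explored from the image of $z$, which has at most $2\ell$ possible positions in $F$. This multiplies the bound \eqref{eq:oneF} by $2\ell/n$, so these maps contribute at most $n^{-1-3.5\xi}w_q(\cC)\le n^{-3\xi}$ in total.

For each remaining map, $V(F)$ contains $\varphi_0(a)$ for some $a\in A$ that is within distance $\ell$ of $z$ and has a neighbor outside $A$. For a given $\ell$ there are at most $\Delta^{\ell+1}$ such $a$, and their images are light. These maps therefore contribute at most $\sum_{\ell\ge1}\Delta^{\ell+1}n^{2\xi-3.5\xi\ell}=O(n^{-1.5\xi})$.
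\end{proof}

\subsection{Proof of the Reservoir Lemma}
Here and in the next subsection we remove forbidden maps by resampling, and bound the number of rounds by a witness argument in the manner of Moser and Tardos \cite{MT}.

\begin{proof}[Proof of Lemma \ref{lem:res}]
We use the notation above with $n:=N$, and let $\eps\ll d,1/h$. We may assume that $V(G)=\bigcup_iR_i$. Up to isomorphism there are $\exp(O(N\log N))$ colored graphs $H$ to consider. By Corollary \ref{cor:cover} with $t=N\log^2N$, it suffices to fix $H$ and a family $\cC$ with $w_q(\cC)\le N\log^2N$, and to find an embedding of $H$ in $G$ that respects the coloring and contains no forbidden map. Here $A=\emptyset$, which is safe.

Let $H^*$ be obtained from $H$ by replacing each vertex by $h+1$ numbered copies and each edge by a complete bipartite graph. Embed $H^*$ one vertex at a time, as follows. Each unembedded vertex has a candidate set, consisting of the vertices in its part $R_i$ that are adjacent to the images of its embedded neighbors. Map the current vertex to a uniformly random unused candidate that is adjacent to at least a $d/2$ fraction of the candidate set of each unembedded neighbor. By (R1), there are always at least
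$$\big((d/2)^{(h+1)\Delta}-(h+1)\Delta\eps-o(1)\big)N$$
choices. So the resulting embedding is $(K/N)$-spread for a constant $K$.

Let $f_1$ be the embedding of $H$ given by the first copies. For $j\le h$, obtain $f_{j+1}$ from $f_j$ by passing to the next copy of every vertex that lies in the domain of a forbidden map contained in $f_j$. A forbidden map in $f_{j+1}$ must use a vertex that has just moved, since otherwise it would be contained in $f_j$ and all its vertices would have moved. So if $f_{h+1}$ contains a forbidden map, there are forbidden maps $\sigma_j\subseteq f_j$, for $1\le j\le h+1$, such that consecutive ones have intersecting domains.

The pairs in $\sigma_1,\dots,\sigma_{h+1}$ refer to distinct vertices of $H^*$, because all of $\dom\sigma_j$ moves when $f_{j+1}$ is formed. Summing over the choices of copies, a given sequence occurs with probability at most $\prod_ja(\sigma_j)$, where $a(\sigma)=((h+1)K/N)^{|\sigma|}$. We have $|\sigma|a(\sigma)\le\theta^{|\sigma|}$. Sum over $\sigma_{h+1},\sigma_h,\dots,\sigma_1$ in this order, using Lemma \ref{lem:local} each time. The total probability is at most $N\cdot N^{-(h+1)\xi}=N^{-\xi}<1$, so some outcome of $f_{h+1}$ is as required.
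\end{proof}

\subsection{Spanning Embeddings without Forbidden Maps}
In a spanning embedding there are no spare vertices, so we resample by swapping images, as Sauer and Spencer did in \cite{SS}. The partners for the swaps are absorbers in the sense of \cite{RRS}. Their existence rests on an observation also used in \cite{LY}: a vertex outside every $K_r$ can have its neighbors placed so that it may occupy either of two prescribed positions.

\begin{lemma}\label{lem:avoid}
Let $(G,H)$ be admissible, and let $\varphi_0$ embed $H[A]$ in $G$, where $|A|\le n/\log n$. Let $\cB$ be a family of nonempty partial injections from $V(H)\setminus A$ to $V(G)\setminus\varphi_0(A)$ such that, for every vertex $z$ of $H$ or $G$,
\begin{equation}\label{eq:local}
\sum_{\sigma\in\cB\text{ involving }z}\theta^{|\sigma|}\le n^{-\xi}.
\end{equation}
Then $\varphi_0$ extends to an embedding of $H$ in $G$ that contains no member of $\cB$.
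\end{lemma}

\begin{proof}
Let $\beta=\eta(2r)^{-r-1}/8$ and $\zeta=\beta/(2h+2)$.

\medskip
{\bf Step 1.} Placing the absorbers.

Greedily choose a set $Y$ of $\lfloor\eta n/(2r)\rfloor$ vertices of $H$, at distance at least $4$ from each other and from $A$. Embed the graphs $H[N[y]]$, $y\in Y$, in turn, each by a uniformly random embedding into the unused vertices of $G$. Together with $\varphi_0$ this gives an embedding $\varphi$ of $H[P]$, where $P=A\cup N[Y]$ and $|P|\le\eta n$.

For $v\in V(G)$ and $T\subseteq V(G)$ with $|T|\le\Delta$, say that $y$ \emph{serves} $(T,v)$ if $\varphi(y)$ is adjacent to all of $T$ and $v$ is adjacent to all of $\varphi(N_H(y))$. As $H$ is $K_r$-free, we can order $N_H(y)$ so that each of its vertices has at most $\Delta-2$ earlier neighbors in $N_H(y)$: if $y$ has degree $\Delta$, put two nonadjacent neighbors last. To build an embedding of $H[N[y]]$ that serves $(T,v)$, place $y$ first and then its neighbors in this order. Each image must be adjacent to at most $\Delta$ given vertices, so it has at least $(1/r-\Delta\gamma-\eta)n\ge n/(2r)$ choices. There are therefore at least $(n/(2r))^{|N[y]|}$ such embeddings.

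It follows that $\varphi\setminus\varphi_0$ is $((2r)^r/n)$-spread, and that each $y$ serves $(T,v)$ with conditional probability at least $(2r)^{-r}$. By Chernoff's inequality, whp every pair $(T,v)$ is served by at least $2\beta n$ vertices. Condition on this event, and apply Lemma \ref{lem:almost} to each outcome. We obtain a random bijection
$$f_0:V(H)\setminus A\to V(G)\setminus\varphi_0(A),$$
which is $(K_0/n)$-spread for a constant $K_0\ge1/\beta$. We also obtain a set $D_0$, disjoint from $P$ and of size at most $\zeta n$, such that $\varphi_0\cup f_0$ embeds $H-D_0$.

\medskip
{\bf Step 2.} Swapping.

We run rounds $j=1,\dots,h+1$. Round $j$ starts from $f_{j-1}$ and a set $D_{j-1}\subseteq V(H)\setminus A$. If $|D_{j-1}|>\zeta n$, the process is aborted. Otherwise, call $y\in Y$ \emph{fresh} as long as it has not taken part in a swap and $N[y]$ is disjoint from $D_0\cup\dots\cup D_{j-1}$. The vertices of $N[y]$ then still have their images from Step 1. For each $x\in D_{j-1}$ in turn, let $v$ be its current image and $T$ the current image of $N_H(x)$. Choose a uniformly random fresh $y$ that serves $(T,v)$, and swap the images of $x$ and $y$. At most $2(h+1)\zeta n=\beta n$ vertices of $Y$ ever cease to be fresh, so there are at least $\beta n$ choices. Let $f_j$ be the resulting bijection, and let $D_j$ be the union of the domains of the members of $\cB$ contained in $f_j$.

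After a swap, all edges at $x$ and $y$ are mapped to edges of $G$, and no other edge has changed its image. Hence $\varphi_0\cup f_j$ embeds $H$ for every $j\ge1$. Moreover $f_j=f_{j-1}\circ\tau_j$, where $\tau_j$ is a product of disjoint transpositions. Each of them has exactly one element in $D_{j-1}$, and together they move all of $D_{j-1}$. Conditionally on the history before round $j$, any $i$ given transpositions all occur in $\tau_j$ with probability at most $(\beta n)^{-i}$.

\medskip
{\bf Step 3.} Bounding the probability of a forbidden map.

Let $K_j=(2+2/\beta)^jK_0$. In what follows, the event $\rho\subseteq f_j$ includes the event that $f_j$ is defined. We claim that every partial injection $\rho$ satisfies
\begin{align}
\Pr[\rho\subseteq f_j]&\le(K_j/n)^{|\rho|}&&\text{for }j\ge0,\label{eq:a}\\
\Pr[\rho\subseteq f_j]&\le(K_j/n)^{|\rho|}\,n^{-(j-1)\xi}&&\text{for $j\ge1$, if $\rho$ contains a member of $\cB$}.\label{eq:b}
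\end{align}

A \emph{pattern} is a set $\tau$ of disjoint transpositions of $V(H)\setminus A$, each meeting $\dom\rho$. Charging each transposition to one of its elements in $\dom\rho$ gives
\begin{equation}\label{eq:patterns}
\sum_\tau(\beta n)^{-|\tau|}\le(1+1/\beta)^{|\rho|}.
\end{equation}
Write $\rho^\tau=\{(\tau(x),v):(x,v)\in\rho\}$. If $\rho\subseteq f_j$, and $\tau$ consists of the transpositions of $\tau_j$ that meet $\dom\rho$, then $\rho^\tau\subseteq f_{j-1}$. So \eqref{eq:a} follows from \eqref{eq:patterns} by induction. This also gives \eqref{eq:b} for $j=1$.

Let $j\ge2$, and suppose that $\sigma\subseteq\rho\subseteq f_j$ with $\sigma\in\cB$. Then some $\sigma'\in\cB$ with $\sigma'\subseteq f_{j-1}$ involves a vertex that $\rho$ also involves. This is clear if $\dom\sigma$ meets $D_{j-1}$. Otherwise $\sigma\not\subseteq f_{j-1}$, so some vertex of $\dom\sigma$ received its image in round $j$ from a vertex of $D_{j-1}$, and that image is involved in a suitable $\sigma'$.

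Let $i=|\im\rho\cap\im\sigma'|$. The map $\rho^\tau\cup\sigma'\subseteq f_{j-1}$ has size $|\rho|+|\sigma'|-i$ and contains a member of $\cB$. If $(x,v)\in\rho$ and $(x',v)\in\sigma'$, then $\tau_j(x)=x'$, and $x\ne x'$ because $x'\in D_{j-1}$ is moved. This gives $i$ transpositions of $\tau$ that are determined by $\rho$ and $\sigma'$. They are distinct, since each has only one element in $D_{j-1}$. The sum of $(\beta n)^{-|\tau|}$ over the patterns containing them is at most $(\beta n)^{-i}(1+1/\beta)^{|\rho|}$. By induction,
\begin{align*}
\Pr[\rho\subseteq f_j]
&\le\sum_{\sigma'}(\beta n)^{-i}(1+1/\beta)^{|\rho|}\Big(\frac{K_{j-1}}n\Big)^{|\rho|+|\sigma'|-i}n^{-(j-2)\xi}\\
&\le\Big(\frac{K_j}{2n}\Big)^{|\rho|}n^{-(j-2)\xi}\sum_{\sigma'}\theta^{|\sigma'|},
\end{align*}
where we used $1/\beta\le K_{j-1}\le\log n$. By \eqref{eq:local}, the last sum is at most $2|\rho|n^{-\xi}\le2^{|\rho|}n^{-\xi}$. This proves \eqref{eq:b}.

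By \eqref{eq:local} and \eqref{eq:a}, the expected size of $D_j$ is at most $n^{1-\xi}$ for $j\ge1$. So whp the process is not aborted. By \eqref{eq:local} and \eqref{eq:b}, the map $f_{h+1}$ contains a member of $\cB$ with probability at most $n^{1-\xi}n^{-h\xi}=n^{-\xi}$. Thus some outcome of $\varphi_0\cup f_{h+1}$ is as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:free}}
Lemmas \ref{lem:local} and \ref{lem:avoid} apply only after the heavy vertices have been covered. We expose the random graph in $h$ rounds and embed larger and larger parts of $H$. The heavy vertices of each round are covered using edges from the earlier rounds.

\begin{proof}
{\bf Step 1.} Layering $H$.

For every $H$ as in the theorem, we fix sets $\emptyset=A_0\subseteq A_1\subseteq\dots\subseteq A_h=V(H)$ and $Z_i\subseteq A_i\setminus A_{i-1}$ such that, for $1\le i\le h$:
\begin{enumerate}[(i)]
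\item $|A_i|=O(n^{i\xi})$, and $|Z_i|=\lceil n^{i\xi}\rceil$ for $i<h$, while $Z_h=\emptyset$;
\item $Z_i$ is independent and has no neighbor in $A_{i-1}$, and $N[A_{i-1}\cup Z_i]\subseteq A_i$;
\item $A_{i-1}\cup Z$ is safe for every $Z\subseteq Z_i$.
\end{enumerate}
We use a closure operation of the kind introduced by Shelah and Spencer \cite{ShS}. Let $g(X)=|X|-(1/\lambda-\xi)e(H[X])$. Since $e(H[X])\le\lambda|X|$, we have $\xi|X|\le g(X)\le|X|$. For $i<h$, greedily choose $Z_i$ with its vertices at distance more than $2h$ from each other and from $A_{i-1}$. Then let $A_i$ minimize $g$ among the supersets of $N[A_{i-1}\cup Z_i]$. This gives (i) and (ii).

For (iii), write $A=A_{i-1}$. By minimality, or by $g\ge0$ if $i=1$, we have $g(A\cup V(J))\ge g(A)$ for every $J\subseteq E_A$. Hence
\begin{equation}\label{eq:closed}
(1/\lambda-\xi)|J|\le|V(J)\setminus A|.
\end{equation}
It suffices to check safety for connected $J\subseteq E_{A\cup Z}$. Let $j=|V(J)\cap Z|$. If $j=0$, use \eqref{eq:closed}. If $j=1$ and $V(J)\cap A=\emptyset$, use $m_1(H)\le\lambda$. In the remaining cases, each vertex of $V(J)\cap Z$ starts a path in $J$ to $A$ or to another vertex of $Z$. The initial segments of length $h$ of these paths are disjoint. So $j\le\xi|J|$, and subtracting this from \eqref{eq:closed} proves (iii).

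\medskip
{\bf Step 2.} Induction on the layers.

Couple so that $G_p$ contains independent copies $G_1,\dots,G_h$ of $G_{p/h}$. Let $\Gamma_i=G_1\cup\dots\cup G_i$, with $\Gamma_0$ empty. A \emph{task of level $i$} is a pair $(H,B)$, where $H$ is as in the theorem and $B\subseteq V(G)$ has size at most $n^{i\xi}$. If $i=h$ we require $B=\emptyset$. A \emph{solution} is an embedding $\varphi$ of $H[A_i]$ in $G$ with $B\subseteq\varphi(A_{i-1}\cup Z_i)$. Let $\mathcal E_i$ be the event that every task of level $i$ has a solution in $\Gamma_i$. Then $\mathcal E_h$ is the conclusion of the theorem.

Fix $i$, and if $i>1$ condition on an outcome of $\Gamma_{i-1}$ satisfying $\mathcal E_{i-1}$. Fix a task $(H,B)$ of level $i$, and let
$$\cF=\big\{\varphi(E(H[A_i]))\setminus E(\Gamma_{i-1}):\varphi\text{ is a solution}\big\}.$$
We show that every $\cC$ with $w_q(\cC)\le t:=n^{i\xi}\log^2n$ is avoided by a member of $\cF$.

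By \eqref{eq:heavy}, the set $B'$ of heavy vertices has size less than $n^{(i-1)\xi}$. If $i=1$, then $B'$ is empty, and we let $\varphi'$ be the empty map. If $i>1$, let $\varphi'$ be a solution in $\Gamma_{i-1}$ of the task $(H,B')$ of level $i-1$. By (ii), every heavy vertex is $\varphi'(a)$ for some $a$ with $N[a]\subseteq A_{i-1}$. Extend $\varphi'$ to $\varphi_0$ by mapping a set $Z\subseteq Z_i$ bijectively onto $B\setminus\im\varphi'$.

The set $A=A_{i-1}\cup Z$ is safe and has size $O(n^{1-\xi})$, and $\varphi_0$ embeds $H[A]$ in $\Gamma_{i-1}$. All vertices outside $\varphi_0(A)$ are light, so Lemma \ref{lem:local} shows that the forbidden maps satisfy \eqref{eq:local}. By Lemma \ref{lem:avoid}, there is an embedding $\varphi\supseteq\varphi_0$ of $H$ in $G$ such that $\varphi(E_A)$ avoids $\cC$. Its restriction to $A_i$ is a solution. The corresponding member of $\cF$ lies in $\varphi(E_A)$, so it avoids $\cC$.

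Since $p/h\ge q\log^3n$, Corollary \ref{cor:cover} applied to $G_i$ shows that the task has a solution in $\Gamma_i$ with probability at least $1-e^{-t}$. Whether it has one depends only on $B$ and on the isomorphism type of $H[A_i]$ with the set $A_{i-1}\cup Z_i$ marked. By (i), there are $\exp(O(n^{i\xi}\log n))$ possibilities for these. So $\mathcal E_i$ fails with conditional probability at most $e^{-t/2}\le n^{-4}$. Summing over $i\le h$ completes the proof.
\end{proof}

\section{Proofs of the Tiling and Absorbing Lemmas}\label{app:tile}

\subsection{Proof of the Tiling Lemma}
We show that most cliques of a spread tiling belong to a system made of whole cliques of the tiling. This lets us use Theorem \ref{thm:PSSS}(a) without analyzing the extremal graphs.

\begin{proof}[Proof of Lemma \ref{lem:tile}]
By Theorem \ref{thm:FKNP}, it suffices to construct an $O(n^{-\Delta})$-spread random tiling that has the required property with probability at least $1/2$. Write $n=rn'+s$ with $0\le s\le\Delta$. The complement of $G$ has maximum degree at most $\lfloor(n+1)/r\rfloor-1$. This equals $n'-1$ if $s<\Delta$, and $n'$ if $s=\Delta$.

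\medskip
{\bf Step 1.} Constructing the tiling.

We first partition $V(G)$ into a clique $S$ of order $s$ and a tiling $M$ with $n'$ members, by a random version of \cite[Proposition 2.2]{LY}. If $s<\Delta$, let $S$ be uniform among the $\Omega(n^s)$ cliques of order $s$, and apply Theorem \ref{thm:PSSS}(a) to $G-S$. If $s=\Delta$, add a vertex adjacent to all others, apply Theorem \ref{thm:PSSS}(a), and let $S$ be the rest of the clique containing the new vertex. In both cases there is a constant $K=K(\Delta)$ such that $M$ is $Kn^{-\Delta}$-spread and
\begin{equation}\label{eq:SM}
\Pr[S=S_0,\ M_0\subseteq M]\le Kn^{-s}(Kn^{-\Delta})^{|M_0|}\qquad\text{for all }S_0,M_0.
\end{equation}

At most $sn'$ vertices outside $S$ have a non-neighbor in $S$. So at most $sn'/(s+1)$ members of $M$ contain more than $s$ such vertices. Choose $Q$ uniformly among the other members of $M$, of which there are at least $n'/r$. Choose $Q'\subseteq Q$ of size $r-s$ such that $S\cup Q'$ is a clique, and let
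$$\cT=(M\setminus\{Q\})\cup\{S\cup Q'\}.$$
Suppose that a given family of $j$ cliques lies in $\cT$ but not in $M$. There are $j$ choices for its member $S\cup Q'$, then at most $2^r$ choices for $S$, and at most $n^s$ for $Q$. By \eqref{eq:SM}, this event has probability at most $j2^rK(Kn^{-\Delta})^j$. Hence $\cT$ is $O(n^{-\Delta})$-spread.

\medskip
{\bf Step 2.} Classifying the cliques.

Let $d\ll1/K,1/r$. We may assume that $\eps\le d$. Put $\eps_1=\eps/(3r^2)$, and let $\eps_0\ll1/b\ll\eps_1$. Independently of $M$, fix an $\eps_0$-regular partition $V_0,V_1,\dots,V_k$ of $G$, with $k\ge1/\eps_0$, $|V_0|\le\eps_0n$ and $|V_1|=\dots=|V_k|$. Write $d_{ij}=d(V_i,V_j)$ and $\mu=n/k^r$.

A \emph{type} is an $r$-set $\tau\subseteq[k]$ such that, for all distinct $i,j\in\tau$, the pair $(V_i,V_j)$ is $\eps_0$-regular and $d_{ij}\ge2d$. Let $M_\tau$ consist of the members of $M$ with one vertex in each $V_i$, $i\in\tau$, and let $W^\tau_i$ be the set of their vertices in $V_i$. The type is \emph{large} if $|M_\tau|\ge d\mu$. A large type is \emph{uniform} if $|d(X,Y)-d_{ij}|\le\eps_1$ for all distinct $i,j\in\tau$ and all $X\subseteq W_i^\tau$, $Y\subseteq W_j^\tau$ of size at least $\eps_1|M_\tau|$. A member of $M$ is \emph{typical} if it has a large uniform type $\tau$ and, for all distinct $i,j\in\tau$, its vertex in $V_i$ has at least $(d_{ij}-\eps_1)|M_\tau|$ neighbors in $W_j^\tau$.

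We bound the expected number of members of $M$ that are not typical. At most $3dn^r$ cliques of $G$ have no type, so in expectation at most $3Kdn$ of them lie in $M$. Types that are not large account for at most $k^rd\mu=dn$ members. In a large uniform type, at most $r^2\eps_1|M_\tau|$ members are not typical, which gives at most $dn$ in total.

It remains to treat the large types that are not uniform. Call a sequence in $V_i^b\times V_j^b$ \emph{deviant} if the average entry of its adjacency matrix differs from $d_{ij}$ by more than $\eps_1/2$. By (R2) and Hoeffding's inequality, in an $\eps_0$-regular pair at most a fraction $\beta:=3\exp(-\eps_1^2b^2/2)$ of the sequences are deviant. Let $\Lambda$ count the choices of a type $\tau$, distinct $i,j\in\tau$, and distinct $Q_0,\dots,Q_{2b}\in M_\tau$ such that the vertices of $Q_1,\dots,Q_b$ in $V_i$ and of $Q_{b+1},\dots,Q_{2b}$ in $V_j$ form a deviant sequence. As $M$ is $Kn^{-\Delta}$-spread,
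$$\mathbb E\Lambda\le k^rr^2\beta\big((n/k)^rKn^{-\Delta}\big)^{2b+1}=r^2\beta K^{2b+1}\mu^{2b}n.$$
Suppose that $X$ and $Y$ show a large type $\tau$ not to be uniform. The average entry for a random sequence in $X^b\times Y^b$ has expectation $d(X,Y)$, so the sequence is deviant with probability at least $\eps_1/2$. Repeated cliques affect only a $o(1)$ fraction of the choices. Thus $\tau$ contributes at least $|M_\tau|(\eps_1/4)(\eps_1d\mu)^{2b}$ to $\Lambda$. The expected number of members of $M$ in such types is therefore at most
$$\frac{4r^2\beta K^{2b+1}}{\eps_1(\eps_1d)^{2b}}\,n\le dn.$$
The last inequality holds for large $b$, because $\beta$ decays exponentially in $b^2$.

\medskip
{\bf Step 3.} Finding the system.

By Step 2, the clique $Q$ fails to be typical with probability at most $(r/n')(3K+3)dn\le1/2$. Suppose that it is typical, of type $\tau$. For $i\in\tau$, let $U_i$ consist of the vertices in $V_i\setminus Q'$ of the typical members of $M_\tau$. These $r$ sets differ in size by at most one, and the complement of their union is a union of members of $\cT$.

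Each $U_i$ is obtained from $W_i^\tau$ by deleting at most a $2r^2\eps_1$ fraction of it. Hence $|U_i|\ge d\mu/2\ge cn$ for a constant $c>0$. By uniformity, each pair $(U_i,U_j)$ is $2\eps_1$-regular, and its density is within $\eps_1$ of $d_{ij}\ge2d$. By typicality, every vertex of $U_i$ has at least $(d(U_i,U_j)-2\eps_1-2r^2\eps_1)|U_j|$ neighbors in $U_j$. So these sets form an $(\eps,d)$-system.
\end{proof}

\subsection{Proof of the Absorbing Lemma}
To use Lemma \ref{lem:template}, we need a device that can cover any one of $40$ given vertices. We give each of these vertices a clique of its own. Each choice of cliques leaves a different set to be tiled, and we know only that almost all such sets can be tiled. We therefore add many further $40$-fold choices whose outcome does not matter to us, and place the choices that do matter at random among them. Lemma \ref{lem:shatter} then allows us to prescribe the latter freely.

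\begin{proof}[Proof of Lemma \ref{lem:abs}]
Let $\eps\ll d$, and let $C$ be large in terms of $d,\eps,c$. Couple so that $\cQ(C)$ contains three independent copies $\cQ_1,\cQ_2,\cQ_3$ of $\cQ(C/3)$. Call a set \emph{balanced} if it is obtained from $U$ by deleting $O(N\log n)=o(n)$ vertices and has equally many vertices in each $U_i$. By Theorems \ref{thm:PSSS}(b) and \ref{thm:FKNP}, any given balanced set whp has a $K_r$-factor in $\cQ(C/3)$ whose cliques meet every part.

\medskip
{\bf Step 1.} Setting up the templates.

The set $U\setminus\bigcup_iR_i$ is balanced. So whp $\cQ_1$ contains $N$ disjoint cliques inside it, each meeting every part. Fix these and call them \emph{spare}. Let $Z_i$ consist of $R_i$ and the vertices of the spare cliques in $U_i$, so that $|Z_i|=2N-1+e_i$. Choose $Y_i\subseteq U_i\setminus Z_i$ of size $2N$.

For each $i$, place the graph of Lemma \ref{lem:template} between a new abstract set $X_i$ and $Y_i\cup Z_i$, after deleting one vertex of $Z$ if $e_i=0$. For $x\in X_i$, list its neighbors in this template as $z(x,1),\dots,z(x,40)$, with repetitions if necessary. Let $X$ be the disjoint union of the sets $X_i$, and let $b=\lceil100\log n\rceil$.

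For every $i$ and $x\in X_i$ we choose \emph{hubs} $w(x,1),\dots,w(x,b-1)\in U_i\setminus(Y_i\cup Z_i)$, all distinct, with the following property. For all $\ell\in[b]$, $a\in[40]$ and $i'\ne i$, the vertices
\begin{equation}\label{eq:three}
z(x,a),\quad w(x,\ell-1),\quad w(x,\ell)
\end{equation}
have at least $(d/2)^3|U_{i'}|$ common neighbors in $U_{i'}$. Here $w(x,0)$ and $w(x,b)$ are to be ignored. The hubs can be chosen greedily. We ask $w(x,\ell)$ to be adjacent to at least a $d/2$ fraction of each set $N_G(z(x,a))\cap U_{i'}$ and of each set $N_G(z(x,a))\cap N_G(w(x,\ell-1))\cap U_{i'}$. By (R1), this excludes at most $80r\eps|U_i|$ vertices.

Let $W$ be the set of vertices of $U$ that are not hubs and lie in no $Y_i\cup Z_i$. Since $|U_i|-|Z_i|$ does not depend on $i$, the set $W$ is balanced.

\medskip
{\bf Step 2.} Making the random choices.

Let $\Omega=X\times[b]$, and call a triple $(x,\ell,a)\in\Omega\times[40]$ a \emph{slot}. Process the slots in a fixed order. For a slot with $x\in X_i$, consider the cliques of order $\Delta$ that have one vertex in $W\cap U_{i'}$ for each $i'\ne i$, lie in the common neighborhood of the vertices \eqref{eq:three}, and are disjoint from all earlier choices. Let $P(x,\ell,a)$ be a uniformly random one of these. Only $o(n)$ vertices are unavailable, so repeated use of (R1) shows that there are at least $c'n^\Delta$ choices, for a constant $c'=c'(d,c)>0$.

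For $\omega\in[40]^\Omega$, let
$$W(\omega)=W\setminus\bigcup_{(x,\ell)\in\Omega}P(x,\ell,\omega(x,\ell)).$$
Every part loses exactly $3Nb\Delta$ vertices, so $W(\omega)$ is balanced. Let $\cA$ be the set of those $\omega$ for which $\cQ_2$ contains a $K_r$-factor of $G[W(\omega)]$. As $\cQ_2$ is independent of $P$, we have $\mathbb E|\cA|=(1-o(1))40^{|\Omega|}$.

Let $J=\Omega_{1/40}$ be independent of $P$ and $\cQ_2$. Call the pair $(P,J)$ \emph{good} if $\cA$ shatters $J$, and $J$ meets $\{x\}\times[b]$ for every $x\in X$. The first condition holds whp by Lemma \ref{lem:shatter}. The second fails with probability at most $|X|e^{-b/40}=o(1)$. By Markov's inequality, whp $\cQ_2$ is such that $(P,J)$ is good with conditional probability at least $1/2$. Fix such an outcome of $\cQ_2$.

Let $\ell(x)$ be the least $\ell$ with $(x,\ell)\in J$, or $1$ if there is none. The \emph{partner} of the slot $(x,\ell,a)$ is
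$$w(x,\ell)\ \text{ if }\ell<\ell(x),\qquad z(x,a)\ \text{ if }\ell=\ell(x),\qquad w(x,\ell-1)\ \text{ if }\ell>\ell(x).$$
Adding the partner to $P(x,\ell,a)$ gives an $r$-clique of $G$. Let $\cK$ be the family of these cliques over all slots. Given $J$, each vertex is the partner of at most $40^2$ slots, and the partner is the only vertex of its clique outside $W$. Since $P$ is independent of $J$, the family $\cK$ is $(40^2/(c'n^\Delta))$-spread. It remains $O(n^{-\Delta})$-spread after we condition on $(P,J)$ being good. By Theorem \ref{thm:FKNP}, whp $\cQ_3$ contains the family $\cK$ of some good pair. Fix that pair.

\medskip
{\bf Step 3.} Absorbing.

Let $j$ and $L$ be as in the statement, so that $j\le N-1$. Take $N-1-j$ of the spare cliques. The set $Z_i'$ of vertices of $Z_i$ that lie neither in $L$ nor in these cliques has size
$$(2N-1+e_i)-(j+e_i)-(N-1-j)=N.$$
So the $i$th template has a perfect matching between $X_i$ and $Y_i\cup Z_i'$. For $x\in X$, choose $a(x)$ so that $x$ is matched to $z(x,a(x))$. Since $\cA$ shatters $J$, some $\omega\in\cA$ satisfies $\omega(x,\ell(x))=a(x)$ for all $x\in X$.

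Take the cliques of $\cK$ that belong to the slots $(x,\ell,\omega(x,\ell))$ with $(x,\ell)\in\Omega$. They are disjoint, and they cover exactly the hubs, the sets $Y_i\cup Z_i'$, and $W\setminus W(\omega)$. Finally, $\omega\in\cA$ means that $\cQ_2$ contains a $K_r$-factor of $G[W(\omega)]$. Together with the chosen spare cliques, these form a $K_r$-factor of $G[U\setminus L]$.
\end{proof}

\end{document}
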